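\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}

\title{Universality of the Ising Phase Transition\\ on Random Planar Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $d\geq 3$, the Ising model on random $d$-regular planar maps has exactly one critical point, and that its transition is the one found by Boulatov and Kazakov for $d=3$ and $d=4$. The counting exponent is $7/3$ at this point and $5/2$ for every other temperature and magnetic field. The critical exponents follow from an equation of state whose form does not depend on $d$. The results extend to arbitrary weights on finitely many vertex degrees, all at least $3$. We deduce that these decorated maps converge locally, at every temperature and in every field, to a one-ended recurrent map. The proof rests on a sign pattern in the parametrization of the generating functions and on Descartes' rule of signs.
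\end{abstract}

\section{Introduction}
In 1986, Kazakov~\cite{Kaz86} solved the Ising model on random tetravalent planar maps. Boulatov and Kazakov~\cite{BK87} then described its critical behavior on cubic and tetravalent maps. They found a third order phase transition, with exponents $(\alpha,\beta,\gamma,\delta)=(-1,\frac12,2,5)$. At the transition, the factor $n^{-5/2}$ that is usual in the enumeration of rooted planar maps becomes $n^{-7/3}$. Much of the interest of these numbers comes from the prediction that they are \emph{universal}: they should not depend on the family of maps on which the spins live.
\medskip

The rigorous theory has since been developed one model at a time. Bousquet-M\'elou and Schaeffer~\cite{BMS02} recovered the solution bijectively, and Bernardi and Bousquet-M\'elou~\cite{BBM11} treated triangulations and general maps. For triangulations, with spins on vertices or on faces, local limits and interfaces were studied in~\cite{AM22,AMS21,CT23}. The tetravalent model in a magnetic field was analyzed by Duits, Hayford and Lee~\cite{DHL24}, and its four exponents were established by Tokka~\cite{Tok25} from a parametrization of Albenque, M\'enard and Tokka~\cite{AMT25}. In each case, the transition is read from an explicit parametrization that is specific to the model.

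Recently, Tokka~\cite{Tok26} constructed the local limit of uniform $d$-regular bipartite planar maps for all $d$. That paper raises the question of the local limit of $d$-regular maps with an Ising configuration, and proposes a route to it in the antiferromagnetic regime. The restriction has a clear cause. Ising maps can be counted through bipartite maps, by an algebraic system whose size grows with $d$. This system has non-negative coefficients in the antiferromagnetic regime, so that general theorems give its singularity. In the ferromagnetic regime, where the transition takes place, it has coefficients of both signs.
\medskip

In this paper we analyze this system for all degrees, temperatures and fields. We prove that there is a single critical point, and that it is the only point with exponent $7/3$ (Theorem~\ref{thm:count}). We determine the phase diagram and the equation of state near this point, which gives the four exponents of Boulatov and Kazakov (Theorem~\ref{thm:phase}). Finally, we prove local convergence in all regimes (Theorem~\ref{thm:local}). To our knowledge, the existence of a transition was not previously established on $d$-regular planar maps for any $d\geq5$.

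Our starting point is the parametrization of the generating functions by two Laurent polynomials $x$ and $y$. It comes from the two-matrix model~\cite{DKK93,Eyn16}, and we use the version proved bijectively by Albenque and Bouttier~\cite{AB25}. It is well known in physics that critical points correspond to cusps of the curve $(x,y)$, and that cusps of all orders occur when signed weights are allowed~\cite{DKK93}. The problem is to decide which cusps occur at the radius of convergence of a model with positive weights. Our key observation is that all the coefficients of $x$ and $y$, except for three central ones, have the same known sign. This locates the cusps, bounds their order, and forces every critical point to be crossed in the same direction as the temperature decreases.
\smallskip

Section~\ref{sec:def} contains the definitions and statements. Section~\ref{sec:gf} introduces the generating functions and settles the antiferromagnetic regime. We classify the singularities of the ferromagnetic regime in Section~\ref{sec:sing}, and study their dependence on the parameters in Section~\ref{sec:phase}. Local convergence is proved in Section~\ref{sec:local}, and Section~\ref{sec:persp} lists some remaining questions. Two lemmas of a combinatorial nature are proved in the appendices.

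\section{Definitions and main results}\label{sec:def}

\subsection{Maps with spins}
All maps are planar, may have loops and multiple edges, and are rooted at a corner. A \emph{spin map} is a map whose vertices carry spins $\sigma(v)\in\{+1,-1\}$.

Fix $d\geq3$ and a \emph{weight sequence} $q=(q_3,\dots,q_d)$ of non-negative numbers with $q_d>0$. We set $q_k=0$ for other values of $k$. We say that $q$ is \emph{even} if $q_k=0$ for all odd $k$. The case of $d$-regular maps is $q=(0,\dots,0,1)$.

Given $\nu>0$ and a magnetic field $h\in\R$, the \emph{weight} of a spin map is
\[
\prod_{\text{edges }\{v,v'\}}K_{\sigma(v)\sigma(v')}\prod_{\text{vertices }v}q_{\deg v}\,e^{h\sigma(v)},
\qquad K=\lambda\begin{pmatrix}\nu&1\\1&\nu\end{pmatrix}.
\]
The model is \emph{ferromagnetic} if $\nu>1$. We take $\lambda=1/(\nu^2-1)$ in that case, and $\lambda=1$ if $\nu\leq1$.

Let $Z_n$ be the total weight of spin maps with $n$ faces, and let $\P_n$ be the associated probability measure. Set $\ell_k=(k-2)/2$ for even $k$, $\ell_k=k-2$ for odd $k$, and $\ell=\gcd\{\ell_k:q_k>0\}$. By Euler's formula, $Z_n=0$ unless $n\equiv2 \pmod\ell$. Limits involving $Z_n$ or $\P_n$ are taken along this progression.

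\begin{remark}\label{rem:lambda}
For regular maps, $n$ determines the numbers of vertices and edges, so $\lambda$ has no effect on $\P_n$. In general, a factor $\lambda$ per edge can be absorbed by replacing $q_k$ with $\lambda^{k/2}q_k$. Our convention therefore excludes no model. It only specifies how the degree weights vary with $\nu$, and it is the natural choice for the two-matrix model.
\end{remark}

\subsection{The phase transition}

\begin{theorem}\label{thm:count}
For every weight sequence, there is a number $\nu_c\in[\frac d{d-2},\infty)$ with the following property. For all $\nu>0$ and $h\in\R$, there are constants $C,t_c\in(0,\infty)$ such that
\[
Z_n\sim\begin{cases}C\,t_c^{-n}\,n^{-7/3}&\text{if }(\nu,h)=(\nu_c,0),\\ C\,t_c^{-n}\,n^{-5/2}&\text{otherwise.}\end{cases}
\]
\end{theorem}

The \emph{free energy} is $F(\nu,h)=-\log t_c$. The \emph{magnetization} is $M=\partial_hF$, and the \emph{spontaneous magnetization} is $M_0(\nu)=\lim_{h\downarrow0}M(\nu,h)$.

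\begin{theorem}\label{thm:phase}
Fix a weight sequence, let $\nu>1$, and write $\tau=\nu-\nu_c$.
\begin{enumerate}
\item[(i)] The function $F$ is real-analytic outside the half-line $\{h=0,\ \nu\geq\nu_c\}$. We have $M_0(\nu)=0$ for $\nu\leq\nu_c$ and $M_0(\nu)>0$ for $\nu>\nu_c$.
\item[(ii)] There are functions $\varphi$ and $\Psi$, analytic at the origin, with $\varphi(0)=0$, $\varphi'(0)>0$ and $\Psi_0\coloneqq\Psi(0,0)>0$, such that near $(\nu_c,0)$ and outside this half-line,
\begin{equation}\label{eq:state}
h=\Psi(M^2,\tau)\,M\,\big(M^2-\varphi(\tau)\big)^2,\qquad M^2\geq\varphi(\tau).
\end{equation}
Moreover, $M\to0$ as $(\nu,h)\to(\nu_c,0)$.
\item[(iii)] Near $\nu_c$ we have $F(\nu,0)=F_0(\tau)+\max(\tau,0)^3F_1(\tau)$, where $F_0$ and $F_1$ are analytic and $F_1(0)=-\Psi_0\varphi'(0)^3/6$.
\end{enumerate}
\end{theorem}

Thus the transition is of third order, and~\eqref{eq:state} gives the three other exponents:
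\[
M_0\underset{\tau\downarrow0}{\sim}\big(\varphi'(0)\tau\big)^{1/2},\qquad
\partial_hM(\nu,0)\underset{\tau\uparrow0}{\sim}\frac{\tau^{-2}}{\Psi_0\varphi'(0)^2},\qquad
M(\nu_c,h)\underset{h\downarrow0}{\sim}\Big(\frac h{\Psi_0}\Big)^{1/5}.
\]

\subsection{Local convergence}
A \emph{leg} is a dangling half-edge. The \emph{ball} of radius $R$ of a spin map consists of the vertices within distance $R$ of the root vertex, with their spins, and of the edges that have an endpoint within distance $R-1$. The other half-edges at these vertices are kept as legs. A sequence of spin maps converges \emph{locally} if each of its balls is eventually constant. An infinite map is \emph{one-ended} if removing any finite set of vertices leaves exactly one infinite component.

\begin{theorem}\label{thm:local}
For every weight sequence, every $\nu>0$ and every $h\in\R$, the measures $\P_n$ converge weakly for the local topology. Almost surely, the limit is infinite and one-ended, its faces have finite degree, and it is recurrent for the simple random walk.
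\end{theorem}

\section{Generating functions}\label{sec:gf}

In this section, we express the generating functions through a polynomial system, and reduce their asymptotics to a statement about its solution.

\subsection{Maps with a boundary word}
Let $\omega$ be a word in $\{+,-\}$. Consider spin maps whose root vertex has degree $|\omega|$, and has neither a spin nor a weight. Instead, its half-edges carry the successive letters of $\omega$, which serve as spins in the edge weights. Let $W_\omega(t)$ be their generating function, with a weight $t$ per face. We set $W_\varnothing=t$, write $W_j^\pm$ for the constant words of length $j$, and put $\dot W_j^\pm=\partial_tW_j^\pm$. Then
\begin{equation}\label{eq:Z}
\sum_nZ_nt^n=\sum_kq_k\big(e^hW_k^++e^{-h}W_k^-\big).
\end{equation}
Such a map has $1+|\omega|/2+\sum_v(\deg v-2)/2$ faces, where the sum is over non-root vertices. So $W_\omega$ is supported on one residue class modulo $\ell$, and a map with $n$ faces has $O(n)$ edges.

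A non-empty word is \emph{admissible} unless $q$ is even and $|\omega|$ is odd, in which case $W_\omega=0$. A \emph{piece} is a connected spin graph drawn in a disk, with legs ending on the boundary circle, whose degrees belong to the support of $q$. There is a piece with any admissible number of legs: take a long path of vertices, and join adjacent legs in pairs.

\begin{lemma}\label{lem:words}
Each $W_\omega$ is a polynomial in the series $W_j^+$, $j\geq0$. Moreover, for any admissible words $\omega,\omega'$, there are $C>0$ and $k\in\Z$ such that $[t^n]W_\omega\leq C\,[t^{n+k}]W_{\omega'}$ for all $n$.
\end{lemma}
\begin{proof}
The first edge at the root vertex is either a loop, which splits the map, or it can be contracted. This gives
\[
W_{\sigma\omega}=\sum_{\sigma'}K_{\sigma\sigma'}\Big(\sum_{\omega=\omega_1\sigma'\omega_2}W_{\omega_1}W_{\omega_2}+e^{h\sigma'}\sum_kq_kW_{(\sigma')^{k-1}\omega}\Big).
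\]
The terms with $\sigma'=-$ cancel in $\nu W_{+\omega}-W_{-\omega}$. This expresses $W_{-\omega}$ through words with fewer minus signs. Since $W_\omega$ is invariant under cyclic shifts, the first claim follows by induction.

For the second claim, replace the root vertex by a fixed piece with $|\omega|+|\omega'|$ legs, and attach its $|\omega'|$ spare legs to a new root vertex. This operation is injective. It changes the number of faces by a constant and the weight by a bounded factor.
\end{proof}

Consequently, the series indexed by admissible words have a common radius of convergence $t_c$. At a given $t>0$, their derivatives are all finite or all infinite.

\subsection{A parametrization by Laurent polynomials}
Set $\kappa=\lambda(\nu^2-1)$, so that $\kappa\leq0$ if $\nu\leq1$ and $\kappa=1$ if $\nu>1$. Set also
\[
U_\pm(x)=e^{\pm h}\sum_kq_k\frac{x^k}k,\qquad P_\pm=U_\pm',\qquad \cW^\pm(X)=\sum_{j\geq0}W_j^\pm X^{-j-1}.
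\]
Our unknown is the vector $\theta$ formed by $r$ and by $p_k^\pm$ for $0\leq k\leq d-1$. With variables $z,w$ related by $zw=r$, define
\begin{equation}\label{eq:xy}
\begin{aligned}
x&=z+x_0+\nu w-\kappa\sum_{k\geq1}p_k^-w^k,&\qquad x_0&=\lambda(\nu p_0^++p_0^-),\\
y&=w+y_0+\nu z-\kappa\sum_{k\geq1}p_k^+z^k,&y_0&=\lambda(p_0^++\nu p_0^-),
\end{aligned}
\end{equation}
and consider the system
\begin{equation}\label{eq:S}
p_k^+=[z^k]P_+(x),\qquad p_k^-=[w^k]P_-(y),\qquad r=\lambda\big(t+\nu rp_1^-+[z^{-1}]P_+(x)\big).
\end{equation}

\begin{proposition}[after~\cite{AB25}]\label{prop:param}
The system~\eqref{eq:S} has a unique solution $\theta(t)$ that is analytic at $0$ with $r(0)=0$ and $p_k^\pm(0)=e^{\pm h}q_{k+1}$. It is algebraic, and
\begin{gather}
\dot W_j^+=[z^0]x^j,\qquad \dot W_j^-=[w^0]y^j,\label{eq:pointed}\\
\nu x-\kappa P_+(x)-y=\kappa\,\cW^+(x),\qquad \nu y-\kappa P_-(y)-x=\kappa\,\cW^-(y).\label{eq:disk}
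\end{gather}
The last two identities are expansions at $z=\infty$ and at $w=\infty$, respectively.
\end{proposition}
\begin{proof}
At the given initial point, the Jacobian matrix of the right-hand side of~\eqref{eq:S} is strictly triangular for the order $r$, $p_0^\pm$, $(p_k^\pm)_{k\geq1}$. The implicit function theorem gives an algebraic solution, whose Taylor coefficients are polynomials in $\nu$, $\lambda$ and $q$.

We now quote the results summarized in~\cite[Section~1.3]{AB25}, in dual form and with a rescaled variable. Let $B_j^\pm$ count the properly bicolored maps whose root vertex has degree $j$ and color $\pm$. Each face has a formal weight $T$, and each non-root vertex of degree $k\leq d$ and color $\pm$ has a formal weight $T_k^\pm$. Then there are a formal series $r$ and Laurent polynomials $x,y$, where $x-z$ is a polynomial in $w=r/z$ and $y-w$ is a polynomial in $z$, such that
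\begin{gather*}
\partial_TB_j^+=[z^0]x^j,\qquad \partial_TB_j^-=[w^0]y^j,\\
y-\sum_kT_k^+x^{k-1}=\sum_{j\geq0}B_j^+x^{-j-1},\qquad x-\sum_kT_k^-y^{k-1}=\sum_{j\geq0}B_j^-y^{-j-1}.
\end{gather*}
Regard $\nu$ as a formal variable and $\lambda$ as a constant. Take $T=-\kappa t$, $T_2^\pm=\nu$, and $T_k^\pm=-\kappa e^{\pm h}q_k$ for $k\neq2$. As in~\cite{BMS02}, erasing the non-root vertices of degree $2$ leaves a spin map, with edge weights $\nu/(1-\nu^2)$ and $1/(1-\nu^2)$, that is, $-K/\kappa$. Euler's formula gives $B_j^\pm=-\kappa W_j^\pm$, hence~\eqref{eq:pointed} and~\eqref{eq:disk}.

Extracting coefficients in~\eqref{eq:disk} yields~\eqref{eq:xy} and~\eqref{eq:S}, and this system has only one solution in formal series. Finally, the identities are polynomial in $\nu$ and $\lambda$ coefficient by coefficient, so they hold for all values of these parameters.
\end{proof}

In particular, every $W_\omega$ is algebraic. The next lemma provides signs that cannot be read from~\eqref{eq:S} when $\kappa>0$.

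\begin{lemma}\label{lem:pos}
For $j,k\geq0$, the coefficient $[z^k]x^j$ is a universal polynomial in $\dot W_1^+,\dot W_2^+,\dots$ with non-negative coefficients, and $[w^k]y^j$ is the same polynomial in $\dot W_1^-,\dot W_2^-,\dots$ In particular, coefficientwise in $t$,
\[
x_0,y_0\geq0,\qquad p_k^\pm\geq e^{\pm h}q_{k+1},\qquad p_1^\pm\geq e^{\pm h}q_d\,\dot W^\pm_{d-2}.
\]
Moreover, $r(\nu-\kappa p_1^-)=[z^{-1}]x$ is a polynomial in the $\dot W_j^+$.
\end{lemma}
\begin{proof}
Let $z(X)$ be the inverse of $x$ at infinity. By Lagrange inversion and~\eqref{eq:pointed},
\[
\frac1{z(X)}=\frac1X\exp\Big(\sum_{j\geq1}\frac{\dot W_j^+}{jX^j}\Big),\qquad [z^k]x^j=\frac jk\,[X^{-j}]\,z(X)^{-k}\quad(k\geq1).
\]
The same holds for $y$, and the inequalities follow. Finally, $2[z^{-1}]x=\dot W_2^+-(\dot W_1^+)^2$.
\end{proof}

\subsection{Asymptotics of the coefficients}
We write $A\asymp B$ when $A/B$ stays between two positive constants.

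\begin{proposition}\label{prop:sing}
The radius $t_c$ is finite. The function $\theta$ continues analytically along $(0,t_c)$ and has a finite limit at $t_c$, where $\nu-\kappa p_1^->0$. There is $m\in\{2,3\}$ such that
\[
|\theta(t_c)-\theta(t)|\asymp(t_c-t)^{1/m}\qquad\text{as }t\uparrow t_c.
\]
If $\nu\leq1$ or $h\neq0$, then $m=2$.
\end{proposition}

The case $\nu>1$ is the subject of Section~\ref{sec:sing}.

\begin{proof}[Proof for $\nu\leq1$]
The system~\eqref{eq:S} has non-negative coefficients. Substitute their values for the unknowns that are constant in $t$, namely $p_{d-1}^\pm$ and, for even $q$, the $p_k^\pm$ with $k$ even. Every other unknown depends on $r$, directly or not, because $t$ enters only through $r$. Conversely, $r$ depends on every non-constant unknown that appears in $x$ or $y$, through $[z^{-1}]x^{d-1}$ and the equations for $p_0^-$ and $p_1^-$.

The unknowns on which $r$ depends thus form an irreducible system. It is non-linear because of the term $rp_1^-$, and its Jacobian matrix at the initial point is nilpotent. The remaining unknowns, which exist only for $\nu=1$, are polynomials in these. By the Drmota--Lalley--Woods theorem (see~\cite[Theorem~VII.6]{FS09} and~\cite{BD15}), the components of such a system have a common finite radius of convergence, at which they are finite and have a square root singularity. This radius is $t_c$, by~\eqref{eq:pointed} and Lemma~\ref{lem:pos}.
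\end{proof}

Proposition~\ref{prop:sing} implies that all the $W_\omega(t_c)$ are finite. Under this condition, we prove the following lemma in Appendix~\ref{app:period}.

\begin{lemma}\label{lem:period}
Each $W_\omega$ is analytic at every point $t$ with $|t|=t_c$ and $t^\ell\neq t_c^\ell$.
\end{lemma}

\begin{corollary}\label{cor:asym}
For every admissible $\omega$, there is $C_\omega>0$ such that $[t^n]W_\omega\sim C_\omega\,t_c^{-n}n^{-2-1/m}$ along the residue class that supports $W_\omega$.
\end{corollary}
\begin{proof}
Since $W_\omega$ is algebraic, Lemma~\ref{lem:period} and singularity analysis~\cite[Theorem~VII.8]{FS09} give $[t^n]W_\omega\sim C_\omega t_c^{-n}n^{-\alpha}$ along this class, for some $\alpha$. By Lemma~\ref{lem:words}, $\alpha$ does not depend on $\omega$. The $\dot W_j^\pm$ are polynomials in $\theta$. Conversely, by Lemma~\ref{lem:pos}, $\theta$ is a Lipschitz function of finitely many of them near $t_c$. The largest of the corresponding differences $\dot W_j^\pm(t_c)-\dot W_j^\pm(t)$ is therefore of order $(t_c-t)^{1/m}$, which forces $\alpha=2+1/m$.
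\end{proof}

\section{Singularities in the ferromagnetic regime}\label{sec:sing}

In this section and the next one, $\nu>1$, so that $\kappa=1$. We prove Proposition~\ref{prop:sing} by studying the plane curve parametrized by $x$ and $y$.

\subsection{Curves and their deformations}
When $r>0$, put $\rho=\sqrt r$, $z=\rho\zeta$, $w=\rho/\zeta$ and $\zeta=e^s$. For functions on the curve, a prime denotes $\partial_s$. We call \emph{curve} a pair $\Gamma=(x,y)$ of real Laurent polynomials such that, for some $\rho>0$, $x-\rho\zeta$ and $y-\rho/\zeta$ are polynomials of degree at most $d-1$ in $1/\zeta$ and in $\zeta$, respectively. By~\eqref{eq:disk}, the curve $\Gamma(t)$ defined by $\theta(t)$ satisfies
\begin{equation}\label{eq:E}
\begin{aligned}
\nu x-P_+(x)-y&=t/z+O(z^{-2})&&(\zeta\to\infty),\\
\nu y-P_-(y)-x&=O(1/w)&&(\zeta\to0).
\end{aligned}
\end{equation}
These are $2d+1$ polynomial equations for the $2d+1$ coefficients of $\Gamma$. We write them as $\cG(\Gamma)=(t,0,\dots,0)$. Multiplying the first line by $x'$ shows that $t=-[\zeta^0]yx'=[\zeta^0]xy'$. Hence~\eqref{eq:E} is invariant under the \emph{spin flip}
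\[
\big(x(s),y(s),h\big)\mapsto\big(y(-s),x(-s),-h\big).
\]
When $q$ is even, $x$ and $y$ are odd in $\zeta$. In that case we only consider odd curves, for which the system is still square, and we identify $\zeta$ with $-\zeta$.

A \emph{cusp} is a common zero $\zeta\in\C^*$ of $x'$ and $y'$. Define
\begin{gather*}
A_+(z)=\sum_{k\geq1}kz^k\,[z^k]U_+(x),\qquad A_-(w)=\sum_{k\geq1}kw^k\,[w^k]U_-(y),\\
H=A_+(z)-A_-(w),\qquad N=z^2+x_0z+w^2+y_0w,
\end{gather*}
where $x_0,y_0$ are the constant terms of $x,y$. For $\Gamma(t)$, the polynomials $A_\pm$ are non-zero and have non-negative coefficients, by Lemma~\ref{lem:pos}. The next lemma is a form of the classical string equation of the two-matrix model~\cite{DKK93}.

\begin{lemma}\label{lem:deform}
Let $\Gamma$ solve~\eqref{eq:E}, and let $(\dot x,\dot y,\dot t,\dot\nu,\dot h)$ solve the linearized equations. Then
\begin{equation}\label{eq:string}
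\dot xy'-\dot yx'=\dot t+\dot hH-\dot\nu N.
\end{equation}
If $\dot t=\dot\nu=\dot h=0$, then $(\dot x,\dot y)=R\cdot(x',y')$ for a rational function $R(\zeta)$. If moreover $R$ has no pole at any cusp, then $\dot x=\dot y=0$.
\end{lemma}
\begin{proof}
Let $E=\nu x-P_+(x)-y$. Then
\[
\dot Ex'-E'\dot x=\big(\dot\nu x^2/2-\dot hU_+(x)\big)'+\dot xy'-\dot yx'.
\]
The left-hand side is $\dot t+O(1/\zeta)$ by~\eqref{eq:E}. This gives the terms of non-negative degree in~\eqref{eq:string}. The second line of~\eqref{eq:E} gives the terms of negative degree in the same way.

If $\dot xy'=\dot yx'$, then $R=\dot x/x'=\dot y/y'$ is regular on $\C^*$ outside the cusps, with $R(\infty)=\dot\rho/\rho$ and $R(0)=-\dot\rho/\rho$. If it has no pole, it is constant, hence zero.
\end{proof}

\subsection{Location of the cusps}
For the curve $\Gamma(t)$, set $f=y'$ and $g=-x'$. By~\eqref{eq:xy},
\begin{equation}\label{eq:fg}
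f=z\big(\nu-\Phi_+(z)\big),\qquad g=w\big(\nu-\Phi_-(w)\big),\qquad \Phi_\pm(v)=\frac r{v^2}+\sum_{k\geq1}kp_k^\pm v^{k-1}.
\end{equation}
If $r>0$, then $\Phi_\pm$ is strictly convex on $(0,\infty)$ and tends to infinity at both ends, by Lemma~\ref{lem:pos}. When they are non-empty, we write
\[
[z_1,z_2]=\{z>0:\Phi_+(z)\leq\nu\},\qquad [w_1,w_2]=\{w>0:\Phi_-(w)\leq\nu\}.
\]
In terms of $z>0$, we have $f\geq0$ exactly on $[z_1,z_2]$, and $g\geq0$ exactly on $[r/w_2,r/w_1]$.

\begin{lemma}\label{lem:interlace}
The radius $t_c$ is finite. The function $\theta$ is analytic on $(0,t_c)$ and has a finite limit at $t_c$. For $t\in(0,t_c]$, we have $r>0$, $p_1^\pm<\nu$, and
\begin{equation}\label{eq:interlace}
r/w_2\leq z_1\leq r/w_1\leq z_2,
\end{equation}
with strict inequalities when $t<t_c$. The curve $\Gamma_c\coloneqq\Gamma(t_c)$ has a cusp.
\end{lemma}
\begin{proof}
As $t\downarrow0$, we have $r\sim\lambda t$ and $z_1\sim w_1\sim\sqrt{r/\nu}$, while $z_2$ and $w_2$ have positive limits. Since $\nu>1$, the strict inequalities hold for small $t$. Let $(0,t_0)\subset(0,t_c)$ be the largest interval on which $\theta$ is analytic, $r>0$, and the strict inequalities hold.

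On this interval $p_1^\pm<\nu$, so $\dot W_{d-2}^+$ is bounded, by Lemma~\ref{lem:pos}. Hence $t_0<\infty$, all the $\dot W_j^\pm(t_0)$ are finite, and the $p_k^\pm$ have finite limits at $t_0$. Since the $p_{d-1}^\pm$ are positive constants, $z_2$ and $w_2$ are bounded, and so is $r<z_2w_2$. Being algebraic, $r$ has a limit. This limit is not $0$, since $r=0$ implies $t=0$ in~\eqref{eq:S}. Therefore~\eqref{eq:interlace} holds at $t_0$, and $p_1^\pm(t_0)<\nu$.

Suppose that $t_0<t_c$. Then $\theta$ is analytic at $t_0$, by Lemma~\ref{lem:pos}, and~\eqref{eq:string} with $\dot t=1$ shows that $\Gamma(t_0)$ has no cusp. An equality in~\eqref{eq:interlace} would be a cusp. So the inequalities are strict at $t_0$ and persist beyond it, a contradiction.

If $\Gamma_c$ had no cusp, then $D\cG(\Gamma_c)$ would be invertible, by Lemma~\ref{lem:deform}. The $\dot W_j^\pm$ would then be analytic at $t_c$, contrary to Pringsheim's theorem.
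\end{proof}

\begin{lemma}\label{lem:real}
Every cusp of $\Gamma_c$ is real and positive (up to sign, when $q$ is even).
\end{lemma}
\begin{proof}
For $t<t_c$, we have $|\Phi_+(z)|<\nu$ when $z_1<|z|<z_2$. By Rouch\'e's theorem, the polynomial $z^2(\nu-\Phi_+(z))$ has exactly two zeros in $|z|<z_2$. One is $z_1$. The other lies in $[-z_1,0)$, because $\Phi_+(-z_1)\leq\nu$. By Hurwitz's theorem, at $t=t_c$ the only possible zeros in $|z|<z_2$ are $z_1$ and one simple zero $z_0\in[-z_1,0)$.

At a zero with $|z|\in\{z_1,z_2\}$, all the terms of $\Phi_+(z)$ must be non-negative. The term $r/z^2$ then forces $z$ to be real. Since $p_k^+\geq e^hq_{k+1}$, such a zero can be negative only if $q$ is even.

The same statements hold for $x'$ in the variable $w$, with a zero $w_0$. Since $r\leq z_2w_2$, every point satisfies $|z|\leq z_2$ or $|w|\leq w_2$. So all cusps are real, which settles the case of even $q$. If $q$ is not even, a negative cusp must be $z_0$ or $w_0$. The next lemma excludes $w_0$, and its image under the spin flip excludes $z_0$.
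\end{proof}

\begin{lemma}\label{lem:left}
Suppose that $q$ is not even and $t=t_c$. Let $w_0<0$ be a simple zero of $x'$ such that $x'\neq0$ for $w_0<w<0$. Then $y'$ does not vanish at $w_0$.
\end{lemma}

This lemma is proved in Appendix~\ref{app:left}.

\subsection{Types of cusps}
A cusp $s_*$ has \emph{type $m$} if an invertible real affine change of coordinates turns $(x,y)$ into a pair $(X,Y)$ that vanishes at $s_*$ to orders exactly $m$ and $m+1$. Equivalently, the non-trivial linear combinations of $f$ and $g$ vanish at $s_*$ to the orders $m-1$ and $m$.

\begin{lemma}\label{lem:type}
If the four numbers in~\eqref{eq:interlace} are equal at $t_c$, then the only cusp of $\Gamma_c$ has type $3$. Otherwise, every cusp of $\Gamma_c$ has type $2$.
\end{lemma}
\begin{proof}
Let $z_*>0$ be the value of $z$ at a cusp. We have $f''-f=-\sum_kk(k^2-1)p_k^+z^k<0$, and similarly $g''-g<0$. So $f''$ and $g''$ are negative at the cusp. A non-trivial combination that vanishes there to order at least $3$ is therefore proportional to $f-cg$, with $c>0$.

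The Laurent polynomial $f-cg$ has non-positive coefficients in degrees $\geq2$, non-negative coefficients in degrees $\leq-2$, and no constant term. Its two extreme coefficients are non-zero. It thus has at most three changes of sign. Suppose that it vanishes to order at least $3$ at $z_*$. By Descartes' rule, the order is exactly $3$ and there is no other positive zero. So $f-cg$ is positive on $(0,z_*)$ and negative on $(z_*,\infty)$.

By~\eqref{eq:interlace}, we have $f=0\leq g$ at $z_1$, so $z_*\leq z_1$. Likewise $g=0\leq f$ at $r/w_1$, so $r/w_1\leq z_*$. Hence $z_1=z_*=r/w_1$. At this point $f'\geq0$, $g'\leq0$ and $f'=cg'$, so both derivatives vanish. This means that $z_1=z_2$ and $w_1=w_2$.

The combinations of $f$ and $g$ have exactly two distinct orders of vanishing at the cusp. If the four numbers are not all equal, we have shown that these orders are at most $2$, so they are $1$ and $2$. If they are equal, both orders are at least $2$ and at most $3$.
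\end{proof}

\begin{lemma}\label{lem:field}
If $h>0$, then $\Gamma_c$ has exactly one cusp. It has type $2$ and is located at $w=w_1$.
\end{lemma}
\begin{proof}
On any fixed map, Griffiths' first inequality~\cite{Gri67} shows that the partition function with a plus spin at the root is at least the one with a minus spin. So $\dot W_j^+\geq\dot W_j^-$, and Lemma~\ref{lem:pos} gives $p_k^+\geq e^{2h}p_k^-$. Hence $\Phi_+>\Phi_-$ on $(0,\infty)$, and $w_1<z_1\leq z_2<w_2$. It follows that $r\leq z_2w_1<z_1w_2$. Thus $r/w_2<z_1$ is not a zero of $f$, and we conclude by Lemmas~\ref{lem:interlace}, \ref{lem:real} and~\ref{lem:type}.
\end{proof}

The case $h<0$ is symmetric. When $h=0$, we have $y(s)=x(-s)$ and $z_i=w_i$, and we drop the indices $\pm$. Then~\eqref{eq:interlace} reads $z_1^2\leq r\leq z_1z_2$, with at least one equality at $t_c$. We say that $\nu$ is:
\begin{itemize}
\item \emph{disordered} if $z_1^2=r<z_1z_2$. There is one cusp, of type $2$, at $s=0$.
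\item \emph{critical} if $z_1^2=r=z_1z_2$. There is one cusp, of type $3$, at $s=0$.
\item \emph{ordered} if $z_1^2<r=z_1z_2$. There are two cusps, of type $2$, at $z_1$ and $z_2$.
\end{itemize}
In all cases, the cusps of $\Gamma_c$ have a common type, which we denote by $m$.

\subsection{Proof of Proposition~\ref{prop:sing}}\label{sec:exponent}

\paragraph*{Normal form}
Fix a cusp of $\Gamma_c$ and affine coordinates $(X,Y)$ as in the definition of its type, such that $X$ has a positive leading coefficient. We use the same affine map for all curves $\Gamma$ near $\Gamma_c$. In the critical case, we take
\begin{equation}\label{eq:XY}
X=x-y,\qquad Y=c\,(2x_c-x-y),
\end{equation}
where $x_c$ is the value of $x$ at the cusp of $\Gamma_c$ and $c>0$. Indeed, $X'=-(f+g)$ and $Y'=c(g-f)$. By symmetry and the proof of Lemma~\ref{lem:type}, they are equivalent to positive multiples of $s^2$ and $s^3$.

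For $\Gamma$ near $\Gamma_c$, there is a unique local coordinate $u$, analytic in $(s,\Gamma)$, real and increasing for real $s$, in which
\[
X=u^m-3au+b.
\]
Here $a$ and $b$ are analytic in $\Gamma$ and vanish at $\Gamma_c$, and $a=0$ if $m=2$. This is the Morse lemma for $m=2$, and the theorem of Chester, Friedman and Ursell~\cite{CFU57} for $m=3$.

Keep $\nu$ and $h$ fixed. Consider the mapping that sends $\Gamma$ to $\cG(\Gamma)$ and to the pairs $(a,b)$ of all the cusps. Its differential at $\Gamma_c$ is injective. Indeed, a vector in its kernel satisfies $\dot X=RX'$ by Lemma~\ref{lem:deform}, and $\dot a=\dot b=0$ gives $R=\dot u/u'$, which has no pole. So for solutions of~\eqref{eq:E} near $(\Gamma_c,t_c)$, writing $\Delta=t-t_c$,
\begin{equation}\label{eq:immersion}
|\Gamma-\Gamma_c|\asymp|\Delta|+\sum_{\text{cusps}}(|a|+|b|).
\end{equation}

\begin{lemma}\label{lem:arc}
Fix a cusp, and put $\delta=\max(|a|^{1/2},|b|^{1/m})$. Along any real-analytic arc of solutions of~\eqref{eq:E} starting from $(\Gamma_c,t_c)$, we have $\Delta=O(\delta^{2m})$ and $\delta^{2m}=O(\Delta)$.
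\end{lemma}
\begin{proof}
On a fixed small annulus around $u=0$, the branch $\xi$ of $X^{1/m}$ that is close to $u$ is a coordinate. Expand $Y=\sum_{j\in\Z}c_j\xi^j$ there. At $\Gamma_c$ we have $\xi=u$, so that $c_j=0$ for $j\leq m$ and $c_{m+1}\neq0$. Along the arc, \eqref{eq:string} becomes
\[
\sum_j\dot c_j\,\xi^{j+m-1}=C\,\dot t\,\frac{ds}{d\xi},\qquad C\neq0.
\]
At $\Gamma_c$, the function $ds/d\xi$ has a non-zero constant term. Moreover, $t$ is monotone near the start of the arc. Integrating gives $c_j=O(\Delta)$ for each $j\leq m$, and $c_{1-m}=(C'+o(1))\Delta$ with $C'\neq0$.

Since $Y$ is holomorphic in $u$, we have $\sum_jc_j[u^{-i}]\xi^j=0$ for $i\geq1$. The coefficient $[u^{-i}]\xi^j$ is $0$ for $j<-i$ and $1$ for $j=-i$. For $j>-i$, it is at most $(C''\delta)^{i+j}$ in modulus, by Cauchy's estimate. The $c_j$ grow at most exponentially. For $m=2$ we obtain
\[
c_{-1}+\tfrac38c_3b^2=O(|\Delta|\delta+\delta^5),
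\]
which proves the claim. For $m=3$ we obtain
\[
c_{-1}-\tfrac43c_4ab=O(|\Delta|\delta+\delta^6),\qquad c_{-2}+c_4\big(\tfrac43a^3+\tfrac29b^2\big)=O(|\Delta|\delta+\delta^7).
\]
The second relation gives $\Delta=O(\delta^6)$, and the first one then gives $ab=O(\delta^6)$. So one of $|a|^3$ and $b^2$ equals $\delta^6$, while the other is $O(\delta^8)$. The second relation now gives $\delta^6=O(\Delta)$.
\end{proof}

Since $\Gamma(t)$ is algebraic, it forms an analytic arc at $t_c$ after a Puiseux change of parameter. If $m=2$, Lemma~\ref{lem:arc} gives $|b|\asymp|\Delta|^{1/2}$ at each cusp. If $m=3$, then $h=0$ and $X$ is odd in $s$, so $b=0$ and $|a|\asymp|\Delta|^{1/3}$. Together with~\eqref{eq:immersion} and Lemmas~\ref{lem:interlace} and~\ref{lem:field}, this proves Proposition~\ref{prop:sing}. It also shows that, for $\nu>1$,
\begin{equation}\label{eq:m3}
m=3\quad\Longleftrightarrow\quad h=0\text{ and $\nu$ is critical.}
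\end{equation}

\section{The phase transition}\label{sec:phase}

We now let $\nu>1$ and $h$ vary. Together with any of its cusps $s_*$, the pair $(\Gamma_c,t_c)$ solves the \emph{extended system}, which consists of~\eqref{eq:E} and of the two equations $x'(s_*)=y'(s_*)=0$.

\subsection{Away from critical points}

\begin{lemma}\label{lem:cont}
The pair $(\Gamma_c,t_c)$ depends continuously on $(\nu,h)\in(1,\infty)\times\R$.
\end{lemma}
\begin{proof}
A map with $n$ faces has $O(n)$ edges and vertices. So $t_c$ is continuous in $(\nu,h)$. By dominated convergence and Lemma~\ref{lem:pos}, the same is true of $\Gamma(t_1)$ for fixed $t_1<t_c$.

Fix $(\nu_0,h_0)$. By Lemma~\ref{lem:arc} and~\eqref{eq:immersion}, an analytic arc of solutions through $\Gamma_c$ on which $t=t_c$ is constant. By the curve selection lemma, $\Gamma_c$ is an isolated solution of~\eqref{eq:E} at $t_c$. Let $B$ be an arbitrarily small closed ball around $\Gamma_c$ that contains no other solution. For $(t,\nu,h)$ near $(t_c,\nu_0,h_0)$, there is no solution on $\partial B$. Choose $t_1<t_c$ close to $t_c$. For $(\nu,h)$ near $(\nu_0,h_0)$, the path $\Gamma(t)$, $t_1\leq t\leq t_c(\nu,h)$, starts inside $B$ and cannot leave it.
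\end{proof}

\begin{lemma}\label{lem:analytic}
If $h\neq0$, or if $h=0$ and $\nu$ is disordered, then $F$ is analytic at $(\nu,h)$, and $M=H(s_*)/t_c$, where $s_*$ is the cusp. Moreover, $M_0(\nu)>0$ if $\nu$ is ordered, and $M_0(\nu)=0$ otherwise.
\end{lemma}
\begin{proof}
There is a single cusp, of type $2$. Linearize the extended system in the unknowns $(\Gamma,t,s_*)$. Evaluating~\eqref{eq:string} at $s_*$ gives $\dot t=0$. So $(\dot X,\dot Y)=R\cdot(X',Y')$, where $R$ has at most a simple pole at $s_*$. Since $Y'$ has a double zero, one of the linearized cusp equations is $\dot Y'(s_*)=0$, and it removes this pole. Thus $\dot\Gamma=0$. The other one is then $X''(s_*)\dot s_*=0$, so $\dot s_*=0$.

By the implicit function theorem and Lemma~\ref{lem:cont}, the triple $(\Gamma_c,t_c,s_*)$ is analytic in $(\nu,h)$. Evaluating~\eqref{eq:string} at $s_*$ gives $\partial_ht_c=-H(s_*)$.

Letting $h\downarrow0$ in Lemma~\ref{lem:field}, we get $M_0=\big(A(r/z_1)-A(z_1)\big)/t_c$. The last claim follows because $A$ is increasing on $(0,\infty)$.
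\end{proof}

\begin{lemma}\label{lem:extreme}
If $\nu$ is ordered, then $\nu\geq d/(d-2)$. The set of disordered values is bounded.
\end{lemma}
\begin{proof}
Write $\Phi(v)=r/v^2+\pi(v)$, where the polynomial $\pi$ has degree $d-2$ and non-negative coefficients. Suppose that $\nu$ is ordered, and put $z_2/z_1=e^{2v}$ with $v>0$. Then $\pi(z_1)=\nu-e^{2v}$ and $\pi(z_2)=\nu-e^{-2v}$. The inequality $\pi(z_2)\leq e^{2(d-2)v}\pi(z_1)$ gives
\[
\nu\geq\frac{\sinh(dv)}{\sinh((d-2)v)}\geq\frac d{d-2}.
\]

Suppose that $\nu$ is disordered. Then $\Phi$ equals $\nu$ and decreases at $\rho$, so
\[
1+\sum_{k\geq1}kp_k\rho^{k-1}=\nu,\qquad \sum_{k\geq2}k(k-1)p_k\rho^{k-1}\leq2.
\]
Hence $1\leq\nu-p_1\leq3$, $q_{k+1}\rho^{k-1}\leq1$, and $|x-x_0|\leq5\rho$ on $|\zeta|=1$. Assume that this holds along a sequence $\nu\to\infty$. Since
\[
p_1=\sum_kq_{k+1}\rho^{k-1}\,[\zeta](x/\rho)^k\to\infty,
\]
we have $x_0/\rho\to\infty$. Expanding the powers of $x$ around $x_0$ then gives $p_1\sim P'(x_0)$ and $p_0\sim P(x_0)$. But $p_0=(\nu-1)x_0$ by~\eqref{eq:xy}, so $P(x_0)/x_0\sim\nu\sim P'(x_0)$. This contradicts $x_0P'(x_0)\geq2P(x_0)$.
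\end{proof}

\subsection{Near a critical point}

\begin{proposition}\label{prop:crit}
Let $\nu_c$ be any critical value. The values slightly below $\nu_c$ are disordered, and those slightly above are ordered. Statements (ii) and (iii) of Theorem~\ref{thm:phase} hold at $\nu_c$.
\end{proposition}

The proof occupies this subsection. We first describe all the solutions of the extended system near the critical one, and then identify those that are equal to $\Gamma_c$. We use the coordinates~\eqref{eq:XY} and write $\tau=\nu-\nu_c$.

\paragraph*{Parametrization of the solutions}
Linearize the extended system at the critical solution, with $\dot\nu=0$. Since $x''(0)=y''(0)=0$, the cusp equations give $\dot X'(0)=\dot Y'(0)=0$, whatever the value of $\dot s_*$. By~\eqref{eq:string}, $\dot t+\dot hH$ has a double zero at $s=0$. As $H(0)=0$ and $H'(0)>0$, we get $\dot t=\dot h=0$. So $(\dot X,\dot Y)=R\cdot(X',Y')$, where $R$ has a pole of order at most $2$. The condition $\dot Y'(0)=0$ removes its term $s^{-2}$, and $\dot X'(0)=0$ then removes its term $s^{-1}$. Hence $\dot\Gamma=0$.

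By the implicit function theorem, the nearby solutions are given by an analytic function $(s_*,\tau)\mapsto(\Gamma,t,h)$. The computation also shows that its derivative in $s_*$ vanishes at the origin. We may therefore replace $s_*$ by the parameter $\mu=u(s_*)$, where $u$ is the coordinate of Section~\ref{sec:exponent}. Write $Y=\sum_jY_ju^j$, and choose $c$ in~\eqref{eq:XY} so that $Y_4=1$ at the origin. The cusp equations say that
\[
a=\mu^2,\qquad \partial_uY=(u-\mu)\,Q(u)
\]
for an analytic function $Q=\sum_jQ_ju^j$. We set $\eta=Q(-\mu)$. By the spin flip, $h$, $b$ and the $Y_j$ with $j$ odd are odd in $\mu$, while $t$, $\eta$ and the $Y_j$ with $j$ even are even in $\mu$.

With dots now denoting derivatives at fixed $u$, equation~\eqref{eq:string} reads
\begin{equation}\label{eq:stringu}
3(u^2-\mu^2)\dot Y-(\dot b-3\dot au)\,\partial_uY=2c\,(\dot t+\dot hH-\dot\tau N)\,\frac{ds}{du}.
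\end{equation}

\paragraph*{The thermal direction}
We claim that, at the origin,
\begin{equation}\label{eq:thermal}
\partial_\tau\eta>0.
\end{equation}
On the line $\mu=0$ we have $a=b=h=0$ and $\eta=2Y_2$. Differentiating in $\tau$ at the origin, \eqref{eq:stringu} gives $\dot t=N(0)$ and
\[
\dot Y=2c\,\frac{N(0)-N(s)}{X'(s)}=-2c\,\frac{N^{(2)}}{X^{(3)}}\Big(1+\Big(\frac{N^{(4)}}{N^{(2)}}-\frac{X^{(5)}}{X^{(3)}}\Big)\frac{s^2}{12}+O(s^4)\Big),
\]
where the derivatives are taken in $s$, at $s=0$. On the one hand, $N=2\rho^2\cosh2s+2x_0\rho\cosh s$ with $x_0\geq0$, so $N^{(2)}>0$ and $N^{(4)}\leq4N^{(2)}$. On the other hand, $X'(s)=-f(s)-f(-s)$ and $f(0)=0$, so
\[
X^{(3)}=2\sum_{k\geq2}k(k^2-1)p_k\rho^k>0,\qquad X^{(5)}=2\sum_{k\geq2}k(k^4-1)p_k\rho^k\geq5X^{(3)}.
\]
Thus $\dot Y_2>0$, which proves~\eqref{eq:thermal}.

\paragraph*{The magnetic direction}
Now let dots denote $\partial_\mu$ at fixed $\tau$. Setting $u=\mu$ in~\eqref{eq:stringu} gives
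\begin{equation}\label{eq:dt}
\dot t=-\dot hH(s_*).
\end{equation}
So the right-hand side of~\eqref{eq:stringu} is $\dot h\,(u-\mu)J(u)$, where $J$ is analytic in $(u,\mu,\tau)$ and positive at the origin. Dividing by $u-\mu$, and then setting $u=-\mu$, we obtain
\begin{gather}
3(u+\mu)\dot Y-(\dot b-6\mu u)\,Q=\dot hJ,\label{eq:mag}\\
\dot h\,J(-\mu)=-(\dot b+6\mu^2)\,\eta.\label{eq:hdot}
\end{gather}

Take $\tau=0$. Then $\Gamma$ differs from the critical curve by $O(\mu^2)$. So $Y_2=O(\mu^2)$ and $Y_4=1+O(\mu^2)$. By parity, $b$ and the $Y_j$ with $j$ odd are $O(\mu^3)$. From $Q_i=\sum_{j\geq i+2}jY_j\mu^{j-i-2}$ we get
\[
Q_0=2Y_2+4\mu^2+O(\mu^4),\quad Q_1=4\mu+O(\mu^3),\quad Q_2=4+O(\mu^2),\quad Q_3=O(\mu).
\]
Therefore $\eta=Q_0+O(\mu^4)$, and $\dot h=O(\mu^4)$ by~\eqref{eq:hdot}. The coefficients of $u^3$ and $u^2$ in~\eqref{eq:mag} give
\[
3\dot Y_2+24\mu=O(\mu^3),\qquad 3\dot Y_1+3\mu\dot Y_2-4\dot b+24\mu^2=O(\mu^4).
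\]
The first relation yields $Y_2\sim-4\mu^2$, hence $Q_0\sim-4\mu^2$ and $Y_1=-\mu Q_0\sim4\mu^3$. The second one then yields $\dot b\sim9\mu^2$. By~\eqref{eq:hdot}, with $J_0$ the value of $J$ at the origin,
\begin{equation}\label{eq:magnetic}
\eta(\mu,0)\sim-4\mu^2,\qquad h(\mu,0)\sim12\mu^5/J_0.
\end{equation}

\paragraph*{Identification of $\Gamma_c$}
By Lemma~\ref{lem:cont}, for $(\nu,h)$ near $(\nu_c,0)$, the curve $\Gamma_c$ with any of its cusps is one of the solutions above. Each of $x'$ and $y'$ has two zeros near $u=0$, one of which is $\mu$. By~\eqref{eq:XY}, the second zeros of $x'$ and of $y'$ are respectively those of
\[
3(u+\mu)-Q(u)/c\qquad\text{and}\qquad 3(u+\mu)+Q(u)/c.
\]
These two functions are increasing near $0$, and their values at $-\mu$ are $-\eta/c$ and $\eta/c$. By~\eqref{eq:interlace}, the second zero of $y'$ is not smaller than that of $x'$. Hence
\begin{equation}\label{eq:phys}
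\eta\leq0,
\end{equation}
with equality if and only if the two second zeros coincide.

\paragraph*{End of the proof}
Define $M=H(s_*)/t$ for all the solutions, in agreement with Lemma~\ref{lem:analytic}. This function is odd in $\mu$, and $\partial_\mu M>0$ at the origin, so $(M,\tau)$ are coordinates. By parity, \eqref{eq:thermal} and~\eqref{eq:magnetic}, $\eta$ is the product of $\varphi(\tau)-M^2$ and of a positive analytic function, where $\varphi$ is analytic, $\varphi(0)=0$ and $\varphi'(0)>0$. Condition~\eqref{eq:phys} becomes $M^2\geq\varphi(\tau)$.

Let $h=0$. If $\nu$ is ordered or critical, then $\eta=0$, which is impossible for small $\tau<0$. If $\nu$ is disordered or critical, then $M=0$, which is impossible for small $\tau>0$. This proves the first claim of the proposition.

For small $\tau>0$, the two cusps of the ordered curve give the two points with $M^2=\varphi(\tau)$. So the function $h$ vanishes on the parabola $\{\eta=0\}$. By~\eqref{eq:hdot}, $\partial_\mu h$ vanishes there too, and $\partial_\mu$ is transverse to the parabola away from the origin. Thus $h$ is divisible by $\eta^2$. Being odd, the quotient is divisible by $M$. This is~\eqref{eq:state}, and $\Psi_0>0$ by~\eqref{eq:magnetic}.

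Finally, let $F_0(\tau)$ be the value of $-\log t$ at $M=0$. It equals $F(\nu,0)$ for $\tau\leq0$. By~\eqref{eq:dt}, we have $\partial_M(-\log t)=M\,\partial_Mh$. For $\tau>0$, an integration by parts gives
\[
F(\nu,0)-F_0(\tau)=-\int_0^{\sqrt{\varphi}}h\,dM=-\varphi^3\int_0^1\Psi(\varphi v^2,\tau)\,v(1-v^2)^2\,dv.
\]
This proves (iii) and completes the proof of Proposition~\ref{prop:crit}.

\subsection{Proof of Theorems~\ref{thm:count} and~\ref{thm:phase}}
The disordered and ordered values are characterized by $r<z_1z_2$ and by $z_1^2<r$, respectively. By Lemma~\ref{lem:cont}, they form two disjoint open subsets of $(1,\infty)$. Neither is the whole interval, by Lemma~\ref{lem:extreme}. So a critical value exists.

The critical values form a closed set, which is discrete by Proposition~\ref{prop:crit}. The interval between two consecutive ones would be ordered near its left end and disordered near its right end, contrary to its connectedness. So there is exactly one critical value $\nu_c$. All smaller values are disordered and all larger values are ordered. In particular, $\nu_c\geq d/(d-2)$.

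Theorem~\ref{thm:count} now follows from~\eqref{eq:Z}, Proposition~\ref{prop:sing}, Corollary~\ref{cor:asym} and~\eqref{eq:m3}. Theorem~\ref{thm:phase} follows from Lemma~\ref{lem:analytic} and Proposition~\ref{prop:crit}.

\begin{remark}
The value $\nu_c$ can be computed from the equations $x'(0)=x''(0)=0$. For $4$-regular maps, they give the known value $\nu_c=4$. For $6$-regular maps, put $G=q_6\rho^4$ and $c=\nu-p_1>0$. Then
\[
x/\rho=\zeta+c\zeta^{-1}-5Gc\,\zeta^{-3}-G\zeta^{-5},\qquad p_1=G(10c^2-25Gc).
\]
The two equations become $c=2-5G$ and $G(15c+10)=1$, whence $\nu_c=(32-2\sqrt{13})/9$.
\end{remark}

\begin{remark}
The tetravalent case provides a check of Theorem~\ref{thm:phase}. Put $\varepsilon=\nu/4-1$. The formulas of~\cite{Tok25} for the spontaneous magnetization and the susceptibility give $\varphi\sim\frac{72}{25}\varepsilon$ and $\Psi_0\varphi^2\sim\frac5{12}\varepsilon^2$. Statement (iii) then gives a singular part $-\varepsilon^3/5$, which agrees with the radii of convergence computed there. The same values give $M(4,h)\sim\frac65\,2^{3/5}h^{1/5}$; this constant is twice the one printed in~\cite{Tok25}.
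\end{remark}

\section{Local convergence of maps with spins}\label{sec:local}

We deduce Theorem~\ref{thm:local} from Corollary~\ref{cor:asym}, following the scheme of~\cite{AMS21,AS03}. Set $\alpha=2+1/m$.

\paragraph*{Convergence}
A \emph{pattern} is a finite rooted spin map with legs in some corners, whose degrees, legs included, belong to the support of $q$. A spin map \emph{contains} the pattern $\mathsf b$ if it is obtained by filling the faces of $\mathsf b$ and connecting the legs. Let $\omega_1,\dots,\omega_k$ be the words formed by the spins of the legs in the faces of $\mathsf b$, and let $\mathrm{wt}(\mathsf b)$ be the weight of its vertices and complete edges. Then
\begin{equation}\label{eq:pattern}
\P_n(\text{the map contains }\mathsf b)=\frac{\mathrm{wt}(\mathsf b)}{Z_n}\,[t^n]\prod_{i=1}^kW_{\omega_i}(t).
\end{equation}
Expand the coefficient as a sum over $n_1+\dots+n_k=n$. One of the $n_i$ is at least $n/k$. By Corollary~\ref{cor:asym}, the terms in which two of the $n_i$ exceed $L$ contribute $O(L^{1-\alpha})$ to~\eqref{eq:pattern}, uniformly in $n$. Hence~\eqref{eq:pattern} converges to
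\[
\frac{\mathrm{wt}(\mathsf b)}{C}\sum_{i=1}^kC_{\omega_i}\prod_{j\neq i}W_{\omega_j}(t_c),
\]
where $C$ is the constant of Theorem~\ref{thm:count}, and $C_\omega=0$ if $\omega$ is empty or not admissible. Having a given ball is the same as containing it as a pattern. Since the degrees are bounded, the sequence $(\P_n)$ is tight. It therefore converges to a measure $\P_\infty$, which is supported on infinite maps.

\paragraph*{Finiteness of the faces}
Let $D$ be the degree of the root face. Take the edge side that follows the root corner along this face, and a side of another edge of the same face. There are at least $D-2$ choices. Pinch their midpoints together across the face, and replace the resulting vertex by a fixed piece with four legs.

This operation is injective, since the piece is found at the end of the root edge. It adds a fixed number $k$ of faces and changes the weight by a bounded factor. So the mean of $D$ under $\P_n$ is at most $2+O(Z_{n+k}/Z_n)$, which is bounded. Thus the root face is finite under $\P_\infty$. Moving the root corner by a fixed sequence of steps around vertices and faces preserves $\P_n$, so all faces are almost surely finite.

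\paragraph*{One end and recurrence}
By the bound $O(L^{1-\alpha})$, almost surely every pattern contained in the limit has only one face that contains infinitely many vertices. Let $S$ be a finite set of vertices. Choose a pattern that includes the boundaries of all the faces incident to $S$. The boundary of its infinite face avoids $S$, and every vertex inside that face is connected to this boundary within the face. So all but finitely many vertices lie in one component of the complement of $S$.

Finally, Benjamini and Schramm~\cite{BS01} proved that every local limit of finite planar graphs with bounded degrees, rooted at a uniform vertex, is recurrent. Our root vertex is biased by its degree, which changes the law by a bounded density. This completes the proof of Theorem~\ref{thm:local}.

\section{Perspectives}\label{sec:persp}

\paragraph*{Other ensembles}
For non-regular weights, we proved uniqueness of the critical point when the size is the number of faces and the temperature varies as in Remark~\ref{rem:lambda}. Another convention amounts to following another path in the space of weights. We do not know whether the path obtained with $\lambda=1$, for instance, always crosses the critical set only once. It would be enough to prove the analogue of~\eqref{eq:thermal} along it.

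\paragraph*{Unbounded degrees}
The signs given by Lemma~\ref{lem:pos} do not depend on a bound on the degrees, but we used algebraicity at several points. We expect the same results for rapidly decaying weights.

\paragraph*{Geometry at criticality}
Theorems~\ref{thm:count} and~\ref{thm:local} provide one critical infinite map for each $d$. These maps are expected to share their large-scale geometry, which should be described by Liouville quantum gravity with parameter $\sqrt3$. Our methods give no information on distances.

\begin{thebibliography}{99}\small
\bibitem{AB25} M.~Albenque and J.~Bouttier. The slice decomposition of planar hypermaps. arXiv:2509.06850, 2025.
\bibitem{AM22} M.~Albenque and L.~M\'enard. Geometric properties of spin clusters in random triangulations coupled with an Ising model. arXiv:2201.11922, 2022.
\bibitem{AMS21} M.~Albenque, L.~M\'enard and G.~Schaeffer. Local convergence of large random triangulations coupled with an Ising model. \emph{Trans. Amer. Math. Soc.} 374, 2021.
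\bibitem{AMT25} M.~Albenque, L.~M\'enard and N.~Tokka. Blossoming bijection for bipartite maps: a new approach via orientations and applications to the Ising model. arXiv:2511.03680, 2025.
\bibitem{AS03} O.~Angel and O.~Schramm. Uniform infinite planar triangulations. \emph{Comm. Math. Phys.} 241, 2003.
\bibitem{BD15} C.~Banderier and M.~Drmota. Formulae and asymptotics for coefficients of algebraic functions. \emph{Combin. Probab. Comput.} 24, 2015.
\bibitem{BS01} I.~Benjamini and O.~Schramm. Recurrence of distributional limits of finite planar graphs. \emph{Electron. J. Probab.} 6, 2001.
\bibitem{BBM11} O.~Bernardi and M.~Bousquet-M\'elou. Counting colored planar maps: algebraicity results. \emph{J. Combin. Theory Ser. B} 101, 2011.
\bibitem{BBG12} G.~Borot, J.~Bouttier and E.~Guitter. A recursive approach to the $O(n)$ model on random maps via nested loops. \emph{J. Phys. A} 45, 2012.
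\bibitem{BK87} D.~V. Boulatov and V.~A. Kazakov. The Ising model on a random planar lattice: the structure of the phase transition and the exact critical exponents. \emph{Phys. Lett. B} 186, 1987.
\bibitem{BMS02} M.~Bousquet-M\'elou and G.~Schaeffer. The degree distribution in bipartite planar maps: applications to the Ising model. arXiv:math/0211070, 2002.
\bibitem{BDG04} J.~Bouttier, P.~Di Francesco and E.~Guitter. Planar maps as labeled mobiles. \emph{Electron. J. Combin.} 11, 2004.
\bibitem{CT23} L.~Chen and J.~Turunen. Ising model on random triangulations of the disk: phase transition. \emph{Comm. Math. Phys.} 397, 2023.
\bibitem{CFU57} C.~Chester, B.~Friedman and F.~Ursell. An extension of the method of steepest descents. \emph{Proc. Cambridge Philos. Soc.} 53, 1957.
\bibitem{DKK93} J.-M. Daul, V.~A. Kazakov and I.~K. Kostov. Rational theories of 2D gravity from the two-matrix model. \emph{Nuclear Phys. B} 409, 1993.
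\bibitem{DHL24} M.~Duits, N.~Hayford and S.-Y. Lee. The Ising model coupled to 2D gravity: genus zero partition function. arXiv:2405.03259, 2024.
\bibitem{Eyn16} B.~Eynard. \emph{Counting Surfaces}, Chapter~8. Birkh\"auser, 2016.
\bibitem{FS09} P.~Flajolet and R.~Sedgewick. \emph{Analytic Combinatorics}. Cambridge University Press, 2009.
\bibitem{Gri67} R.~B. Griffiths. Correlations in Ising ferromagnets. II. External magnetic fields. \emph{J. Math. Phys.} 8, 1967.
\bibitem{Kaz86} V.~A. Kazakov. Ising model on a dynamical planar random lattice: exact solution. \emph{Phys. Lett. A} 119, 1986.
\bibitem{Tok25} N.~Tokka. Ising model with external magnetic field on random planar maps: critical exponents. arXiv:2511.03688, 2025.
\bibitem{Tok26} N.~Tokka. Local limit of random regular bipartite planar maps. arXiv:2604.24677, 2026.
\end{thebibliography}

\appendix

\section{Chains of gadgets and proof of Lemma~\ref{lem:period}}\label{app:period}

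Let $\omega$ be admissible, and let $|t_1|=t_c$ with $t_1^\ell\neq t_c^\ell$. Choose $k$ with $q_k>0$ and $t_1^{\ell_k}\neq t_c^{\ell_k}$. In a map counted by $W_\omega$, a \emph{gadget} is:
\begin{itemize}
\item if $k$ is even, a non-root vertex of degree $k$ with $(k-2)/2$ loops, each bounding a face of degree $1$;
\item if $k$ is odd, two non-root vertices of degree $k$ joined by $k-1$ parallel edges that enclose $k-2$ faces of degree $2$.
\end{itemize}
These loops or parallel edges are \emph{inner} edges, and all the other edges of the map are \emph{outer}. A gadget has two further half-edges. They are not joined to each other, because the map is connected and contains the root vertex. Distinct gadgets have no common vertex. So there are at least as many outer edges as gadgets, and at least a fraction $1/d$ of the edges are outer.

Inserting a gadget on an edge adds $\ell_k$ faces. The generating function of the chains of gadgets that can replace an edge, according to the spins at its ends, is the matrix
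\[
K(t)=\sum_{i\geq0}t^{i\ell_k}K(BK)^i.
\]
Here $B$ collects the weights of the gadgets, and $BK$ has positive entries. Since $W_\omega(t_c)<\infty$, this geometric series converges at $t_c$, hence in a larger disk. By the choice of $k$, we have $|K_{\sigma\sigma'}(t_1)|<K_{\sigma\sigma'}(t_c)$ for all $\sigma,\sigma'$.

The \emph{core} of a map is obtained by erasing all its gadgets simultaneously, once, so that each maximal chain becomes an edge. The maps with a given core $\mathsf c$ are obtained by replacing each edge of $\mathsf c$ with a chain. The only constraint is that each gadget of $\mathsf c$ receives a non-empty chain on one of its inner edges. Their generating function $W^{\mathsf c}(t)$ is therefore the product of:
\begin{itemize}
\item the vertex weights of $\mathsf c$, and a factor $t$ per face of $\mathsf c$;
\item an entry of $K(t)$ per outer edge of $\mathsf c$;
\item one factor per gadget of $\mathsf c$, from a finite list of non-zero series with non-negative coefficients that converge beyond $t_c$.
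\end{itemize}
So there is $c>0$ such that, for every $\varepsilon>0$, all $t$ close enough to $t_1$ and every core with $e$ edges,
\[
|W^{\mathsf c}(t)|\leq(1+\varepsilon)^{3e}(1-c)^{e/d}\,W^{\mathsf c}(t_c).
\]
For small $\varepsilon$, this is at most $W^{\mathsf c}(t_c)$. The sum $W_\omega=\sum_{\mathsf c}W^{\mathsf c}$ thus converges normally near $t_1$, which proves the lemma.

\section{Contraction of clusters and proof of Lemma~\ref{lem:left}}\label{app:left}

We first reduce $\cW^+$ to the generating function of maps without spins, in the spirit of the gasket decomposition~\cite{BBG12}. We then show that its derivative blows up at its first singularity on the left. Throughout, $\nu>1$, $t=t_c$, and $q$ is not even.

\paragraph*{Removing the spins}
As in the Fortuin--Kasteleyn expansion, declare each edge between two minus spins either \emph{open}, with weight $\lambda(\nu-1/\nu)>0$, or \emph{closed}, with weight $\lambda/\nu$. All other edges are closed. The weight of a closed edge is then the product of the factors $(\lambda\nu^\sigma)^{1/2}$ of its two half-edges.

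A \emph{cluster} is a connected component of the graph formed by the minus vertices and the open edges. In a map counted by $W_j^+$, fill each cluster with the content of all its faces except the one that contains the root vertex. Contract each outermost filled cluster to a vertex, and forget the spins. Conversely, in the resulting map, each non-root vertex can be replaced independently by a plus vertex or by a filled cluster with the same number of legs. Hence
\[
W_j^+(t_c)=(\lambda\nu)^{j/2}\,V_j(t_c),
\]
where $V_j(v)$ counts maps without spins whose root vertex has degree $j$, with a weight $v$ per face and a weight $\tilde q_k$ per non-root vertex of degree $k\geq1$. The numbers $\tilde q_k$ are finite and non-negative, they do not depend on $v$, and $\tilde q_k>0$ whenever $q_k>0$.

\paragraph*{The left singularity}
Let $G(X)=\sum_k\tilde q_kX^{k-1}$. By the classical enumeration of pointed maps (see~\cite{BDG04}, or~\cite{AB25} when one color has only degree $2$), there are series $S(v)$ and $D(v)^2$ with non-negative coefficients such that, with $\Lambda=S+D\zeta+D/\zeta$,
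\[
\partial_vV_j=[\zeta^0]\Lambda^j,\qquad S=[\zeta^0]G(\Lambda),\qquad D^2=v+D\,[\zeta]G(\Lambda).
\]
They converge for $v<t_c$, because $S^2+2D^2=\partial_vV_2$. Put $G_i=[\zeta^i]G'(\Lambda)\geq0$ and $x_\pm=S\pm2D$. By positivity, the last two equations can be differentiated in $v$ term by term. Using $[\zeta]G(\Lambda)=D(G_0-G_2)$, we get
\[
(1-G_0)\,\partial_vS=2G_1\,\partial_vD,\qquad 2(1-G_0)\,\partial_vD=G_1\,\partial_vS+1/D,
\]
that is,
\[
(1-G_0-G_1)\,\partial_vx_+=1/D,\qquad (1-G_0+G_1)\,\partial_vx_-=-1/D.
\]
Since $x_+$ increases, $G_0+G_1<1$. As $\tilde q_d>0$, this implies that $S$ and $D$ are bounded on $(0,t_c)$. It also gives $0<-\partial_vx_-\leq1/(2DG_1)$. Now $\tilde q_k>0$ for some odd $k\geq3$, so $G_1\geq\tilde q_kD^{k-2}$. Hence $x_-$ is decreasing, and it is Lipschitz on $[t_c/2,t_c)$.

Summing over $j$ gives, for large $|X|$,
\[
\sum_{j\geq0}\frac{V_j(t_c)}{X^{j+1}}=\int_0^{t_c}\frac{dv}{\sqrt{(X-x_-(v))(X-x_+(v))}},
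\]
where the square root is asymptotic to $X$. The integral is analytic for real $X<x_-(t_c)$. Near this endpoint, the modulus of its derivative is at least a constant times $\int_0^{t_c}(x_-(v)-X)^{-3/2}dv$, which tends to infinity by the Lipschitz bound. So there is a real number $x^*$ such that $\cW^+$ continues analytically along $(-\infty,x^*)$, with a derivative that is unbounded at $x^*$.

\paragraph*{End of the proof}
As $w$ decreases from $0$ to $w_0$, the function $x$ increases from $-\infty$ to $x(w_0)$. On this range $y$ is an analytic function of $x$, and~\eqref{eq:disk} shows that $\nu x-P_+(x)-y$ is the continuation of $\cW^+(x)$.

Suppose that $y'$ vanishes at $w_0$. Since the zero of $x'$ is simple, $dy/dx$ stays bounded near $x(w_0)$. It follows that $x(w_0)<x^*$. The identity $y=\nu x-P_+(x)-\cW^+(x)$ therefore holds in a complex neighborhood of $w_0$, where $x$ is two-to-one. So the parametrization $\zeta\mapsto(x,y)$ has degree at least $2$ onto its image, which is an irreducible algebraic curve.

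However, $|x|$ is large only near $\zeta=\infty$ and $\zeta=0$. Near $\infty$, the function $x$ is injective and $y/x\to\infty$. Near $0$, we have $y/x\to0$. So the image of any large $\zeta$ has only one preimage, and the degree is $1$. This contradiction proves the lemma.

\end{document}
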